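\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{exa}[theorem]{Example}
\newenvironment{example}{\begin{exa}\rm}{\end{exa}}
\newenvironment{proof}{\noindent\textbf{Proof}\quad}{\ $\blacksquare$\par\medskip}

\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\q{\mathfrak q}
\def\z{\mathfrak z}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fl{\mathfrak l}
\def\fr{\mathfrak r}
\def\fs{\mathfrak s}
\def\fu{\mathfrak u}
\def\fv{\mathfrak v}
\def\ga{\gamma}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\vfi{\varphi}
\def\wt{\widetilde}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\step}[1]{\par\medskip\noindent$\bullet$ \emph{#1}}

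\begin{document}

\title{On the temperedness of actions of linear algebraic groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a local field of characteristic zero, $G$ a linear algebraic group over $k$, and $X$ a smooth $G$-variety. We determine when the unitary representation of $G$ on $L^2(X)$ is tempered, that is, weakly contained in the regular representation. Benoist and Kobayashi solved this problem for real reductive groups; here $G$ is arbitrary.

To every linear form $\eta$ on the Lie algebra $\g$ we attach a unipotent ideal $\n(\eta)$ of its stabilizer. For an algebraic subgroup $H$, we show that $L^2(G/H)$ is tempered if and only if $2\rho_\h\leq\rho_\g+\rho_{\n(\eta)}$ on the stabilizer in $H$ of every $\eta\in\h^\perp$, where $\rho_V$ is half the sum of the absolute values of the weights of $V$. A similar criterion holds for the representation induced by any unitary character of $H$.

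We begin with groups whose unipotent radical is a Heisenberg group, for which we estimate matrix coefficients by means of Harish-Chandra's function and the metaplectic representation. The general case is reduced to this one by induction on the dimension.
\end{abstract}

\section{Introduction}

Let $G$ be a second countable locally compact group, with regular representation $\la_G$ on $L^2(G)$. A unitary representation $\pi$ of $G$ is said to be \emph{tempered} if it is weakly contained in $\la_G$, that is, if $\Vert\pi(\vfi)\Vert\leq\Vert\la_G(\vfi)\Vert$ for every $\vfi\in L^1(G)$. An action of $G$ on a manifold $X$ defines a unitary representation on the space $L^2(X)$ of square-integrable half-densities. Temperedness of $L^2(X)$ means that harmonic analysis on $X$ involves only representations from the reduced dual of $G$. Benoist and Kobayashi asked for a necessary and sufficient condition on the pair $(G,X)$ for this to happen (see \cite{BK1} and \cite[Basic Problem 2.1]{Ko}). We solve this problem for algebraic actions of arbitrary linear algebraic groups.

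Let $k$ be a local field of characteristic zero. By an algebraic group, or a variety, we mean the set of $k$-points of a linear algebraic group, or of a variety, defined over $k$. Lie algebras are denoted by gothic letters. A \emph{cocharacter} of an algebraic group $H$ is an algebraic homomorphism $\ga:k^*\to H$. If $V$ is a finite-dimensional algebraic representation of $H$ on which $\ga$ has the weights $n_1,\dots,n_d$, we set
$$
\rho_V(\ga)=\frac12\left(|n_1|+\dots+|n_d|\right).
$$
This number is additive in exact sequences and is the same for $V$ and $V^*$.

Assume for a moment that $k=\mathbf R$ and that $G$ is reductive. By \cite{BK1} (for reductive $H$) and \cite{BK2} (in general), $L^2(G/H)$ is tempered if and only if $2\rho_\h\leq\rho_\g$. This inequality is analysed in \cite{BK3} and \cite{BK4}. Arbitrary closed subgroups of semisimple Lie groups are treated in \cite{BL}, and more general induced representations of real reductive groups are studied in \cite{TI}. For $p$-adic symmetric spaces and spherical varieties, see \cite{GO} and \cite{BP2}.

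For a non-reductive real group $G$, the closest result is \cite[Theorem 1.1]{BK4}: the \emph{restriction} of $L^2(G/H)$ to a Levi subgroup $L$ of $G$ is tempered if and only if $\rho_\fl\leq2\rho_{\g/\h}$. This condition is necessary for the temperedness of $L^2(G/H)$ as a representation of $G$, but it is not sufficient (Example~\ref{Exa}). We will see that it is one member of a family of inequalities indexed by the annihilator $\h^\perp$ of $\h$ in $\g^*$.

Let $\eta\in\g^*$, with stabilizer $G_\eta$ for the coadjoint action. Define algebraic subalgebras $\g=\g_0\supset\g_1\supset\cdots$ by
$$
\g_{i+1}=\{Y\in\g_i\ :\ \eta([Y,\fu_i])=0\},
$$
where $\fu_i$ is the unipotent radical of $\g_i$. They all contain $\g_\eta$. Let $\g_\infty$ and $\fu_\infty$ be the eventual values of $\g_i$ and $\fu_i$, and set
$$
\n(\eta)=\g_\eta\cap\fu_\infty .
$$
This is a unipotent ideal of $\g_\eta$, normalized by $G_\eta$. Reductions of this kind are familiar from Duflo's work \cite{Du}. If $G$ is reductive, then $\n(\eta)=0$ for every $\eta$; for any $G$, the ideal $\n(0)$ is the unipotent radical of $\g$. Our main theorem reads as follows.

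\begin{theorem}
\label{Theo1}
Let $G$ be an algebraic group over $k$ acting on a smooth variety $X$. Then the three conditions below are equivalent.
\begin{itemize}
\item[(i)] The representation of $G$ on $L^2(X)$ is tempered.
\item[(ii)] For every $x\in X$, every $\eta\in\g_x^\perp$, and every cocharacter $\ga$ of $G_x\cap G_\eta$, we have
$$
\rho_\g(\ga)\leq2\rho_{T_xX}(\ga)+\rho_{\n(\eta)}(\ga).
$$
\item[(iii)] The condition in (ii) holds for almost every $x\in X$.
\end{itemize}
\end{theorem}

The proof goes through a statement about monomial representations. Fix a non-trivial unitary character $\psi$ of $k$. For a unitary character $\chi$ of an algebraic group $H$, let $f_\chi\in\h^*$ be the linear form which vanishes on the Lie algebras of the reductive subgroups of $H$ and satisfies $\chi(\exp Y)=\psi(f_\chi(Y))$ for every nilpotent $Y\in\h$ (see Section~\ref{S-Basic}).

\begin{theorem}
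\label{Theo2}
Let $H$ be an algebraic subgroup of an algebraic group $G$ over $k$, and $\chi$ a unitary character of $H$. Then $\ind_H^G\chi$ is tempered if and only if
$$
2\rho_\h(\ga)\leq\rho_\g(\ga)+\rho_{\n(\eta)}(\ga)
$$
for every $\eta\in\g^*$ extending $f_\chi$ and every cocharacter $\ga$ of $H\cap G_\eta$.
\end{theorem}

For $\chi=1$ and $\eta=0$, this is the inequality from \cite{BK4}. The other forms $\eta$ cannot be dispensed with.

\begin{example}
\label{Exa}
Let $U$ be the Heisenberg group of the symplectic space $(k^2)^m$, where $m\geq1$, and $Z$ its centre. Take $H=SL_2(k)$ and $G=H\ltimes U$. It is enough to consider $\ga(t)={\rm diag}(t,t^{-1})$, for which $\rho_\h=2$ and $\rho_\g=2+m$. A form $\eta\in\h^\perp$ fixed by $\ga$ is determined by its restriction to $\z$. For $\eta=0$ we have $\n(\eta)=\fu$, and the inequality $4\leq2+2m$ always holds. For $\eta\neq0$ we have $\n(\eta)=\z$, and the inequality is $4\leq2+m$. So $L^2(G/H)$ is tempered exactly when $m\geq2$, although its restriction to the Levi subgroup is always tempered.

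Notice also that $L^2(G/HZ)$ is tempered for $m=1$. Thus, in contrast with the reductive case, temperedness can be lost when the subgroup is made smaller.
\end{example}

We record two immediate consequences. The first one is Theorem~\ref{Theo2} for a reductive group.

\begin{corollary}
\label{Cor1}
Let $G$ be a reductive group over $k$, $H$ any algebraic subgroup, and $\chi$ any unitary character of $H$. Then $\ind_H^G\chi$ is tempered if and only if $2\rho_\h\leq\rho_\g$ on the cocharacters of $H$.
\end{corollary}

This carries the criterion of \cite{BK2} over to $p$-adic fields, where we know of no earlier treatment of arbitrary non-reductive subgroups. Our proof does not rely on the real case. The second consequence follows from Theorem~\ref{Theo1}, since the formation of $\n(\eta)$ commutes with extension of scalars.

\begin{corollary}
\label{Cor2}
Let $G$ and $X$ be as in Theorem~\ref{Theo1}, and $k'$ a finite extension of $k$. If $L^2(X(k'))$ is a tempered representation of $G(k')$, then $L^2(X)$ is a tempered representation of $G$.
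\end{corollary}

There are two stages in the proof of Theorem~\ref{Theo2}. We start with groups whose unipotent radical is a Heisenberg group. For these, the representation is the tensor product of the metaplectic representation with a representation of a reductive group, whose matrix coefficients are controlled by an integral of Harish-Chandra's function over a subgroup. We then reach arbitrary groups by Fourier analysis along abelian normal subgroups. The use of Mackey theory and of metaplectic decay for non-reductive groups goes back to Howe and Moore \cite{HM}; it is combined with Herz's majoration to bound convolution operators in \cite{BG}. To obtain an exact criterion, we need to know that the reduction loses nothing, on either the analytic or the algebraic side. This is the content of Propositions~\ref{Pro-Mackey} and~\ref{Pro-Ideal}.

Sections~\ref{S-Basic}--\ref{S-Ideal} contain the tools for the reduction. Groups with a Heisenberg radical are dealt with in Sections~\ref{S-HC}--\ref{S-Jacobi}, and both theorems are proved in Section~\ref{S-End}.

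\section{Some basic facts on tempered representations and algebraic groups}
\label{S-Basic}

We write $\pi\prec\sigma$ for weak containment, $A\ll B$ if $A\leq CB$ for a constant $C$, and $A\asymp B$ if $A\ll B\ll A$. Hilbert spaces are separable, except for direct sums appearing on the right of the sign $\prec$. The absolute value of $k$ is normalized by Haar measure.

Weak containment is preserved by restriction, induction and tensor products. The first three facts below are standard (see \cite[Appendices F and G]{BHV}). The fourth is \cite[Theorem 1]{CHH}, which is valid for every locally compact group.
\begin{itemize}
\item[(T1)] Temperedness is preserved by restriction to, and induction from, closed subgroups. All unitary representations of an amenable group are tempered.
\item[(T2)] If $N$ is a closed amenable normal subgroup, the lift to $G$ of a tempered representation of $G/N$ is tempered. The converse holds if $N$ is finite.
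\item[(T3)] If $N$ is a closed normal subgroup with $G/N$ amenable and $\pi|_N$ is tempered, then $\pi$ is tempered, because $\pi\prec\ind_N^G(\pi|_N)$.
\item[(T4)] If, for $v$ in a total set of vectors, $g\mapsto\langle\pi(g)v,v\rangle$ belongs to $L^{2+\eps}(G)$ for all $\eps>0$, then $\pi$ is tempered.
\end{itemize}

An algebraic group $H$ has a Levi decomposition $H=R\ltimes U_H$, where $U_H$ is the unipotent radical, and every reductive subgroup lies in a conjugate of $R$. Passing to the quotient by a unipotent normal subgroup commutes with taking $k$-points, and the cocharacters of such a quotient lift. The orbits of $H$ in a smooth variety are locally closed submanifolds. Connected components without $k$-points play no role and are discarded.

Let $\chi$ be a unitary character of $H$. Its restriction to $U_H$ equals $\psi\circ F$ for a unique algebraic homomorphism $F:U_H\to k$. Being invariant under $H$, this extends to a homomorphism $F:H\to k$ which is trivial on $R$. The character $\chi\cdot(\psi\circ F)^{-1}$ of $H/U_H$ is trivial on unipotent elements, since these have conjugates tending to $e$ by the Jacobson--Morozov theorem. Hence the differential of $F$ is the form $f_\chi$ of the introduction. It is $H$-invariant, and its formation commutes with restriction to algebraic subgroups.

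Let $V$ be a finite-dimensional vector space over $k$ and $B$ a compact neighbourhood of $0$. Set
$$
\Theta_V(g)=|\det g|^{-1/2}\vol(B\cap gB),\qquad g\in GL(V).
$$
Up to $\asymp$, this function does not depend on $B$. It is therefore \emph{slowly varying}: by this we mean that $\Theta_V(cgc')\asymp\Theta_V(g)$ for $c,c'$ in any fixed compact set. If a split torus $T$ acts on $V$ with weights $\alpha_j$, then
\begin{equation}
\label{E-Theta}
\Theta_V(a)\asymp\prod_j\min\left(|\alpha_j(a)|,|\alpha_j(a)|^{-1}\right)^{1/2},\qquad a\in T.
\end{equation}
In particular, $\Theta_V(\ga(t))\asymp|t|^{-\rho_V(\ga)}$ for $|t|\geq1$. If $V$ is a representation of $H=R\ltimes U_H$, then
\begin{equation}
\label{E-Triang}
\Theta_V(ru)\ll\Theta_V(r),\qquad r\in R,\ u\in U_H.
\end{equation}
To see this, choose an $R$-stable decomposition $V=\bigoplus V_i$ for which $U_H$ is block unitriangular, take $B=\prod B_i$, and apply Fubini's theorem. The slices have the form $B_i\cap(rB_i+c)$, and each lies in a translate of $(B_i-B_i)\cap r(B_i-B_i)$.

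\section{Representations attached to the orbits of an action}
\label{S-Orbits}

Let $M$ be an algebraic group acting on a smooth variety $\mathcal Y$, and $c:M\times\mathcal Y\to\mathbf S^1$ a continuous cocycle. Denote by $\pi^c$ the representation of $M$ on $L^2(\mathcal Y)$ twisted by $c$. For $y\in\mathcal Y$, the function $c_y=c(\cdot,y)$ is a character of the stabilizer $M_y$, and $M_y$ acts linearly on the normal space $N_y=T_y\mathcal Y/\m y$. Call $y$ \emph{regular} if the dimension of the orbits is constant near $y$. Almost every point is regular.

\begin{lemma}
\label{Lem-Orbits}
\begin{itemize}
\item[(i)] For every $y\in\mathcal Y$, we have $\ind_{M_y}^M(c_y\otimes L^2(N_y))\prec\pi^c$.
\item[(ii)] For every conull subset $\mathcal Y_0$, we have $\pi^c\prec\bigoplus_{y\in\mathcal Y_0}\ind_{M_y}^Mc_y$.
\item[(iii)] If $y$ is regular, then $\rho_{N_y}$ vanishes on the cocharacters of $M_y$.
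\item[(iv)] If $V$ is an algebraic representation of $M$, with semisimplification $V^{\rm ss}$, then $L^2(V^{\rm ss})\prec L^2(V)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The induced representation, call it $\pi_0$, acts on the half-densities on the normal bundle of the orbit $\mathcal O=My$. Take local coordinates $(s,n)$, with $n\in k^r$, on an open subset of $\mathcal Y$ in which $\mathcal O$ is given by $n=0$. They trivialize the normal bundle. Let $\vfi(s,n)$ be a continuous function with compact support on the corresponding part of this bundle. For small $\eps\in k^*$, the function
$$
\vfi_\eps(s,n)=|\eps|^{-r/2}\vfi(s,n/\eps)
$$
defines a vector in $L^2(\mathcal Y)$ with the same norm as $\vfi$.

Let $g\in M$. If $gs$ lies in the chart, then
$$
g(s,\eps n)=\left(gs+O(\eps),\ \eps\, d_sg(n)+O(\eps^2)\right),
$$
where $d_sg$ is the map induced on normal spaces. Otherwise, $g(s,\eps n)$ lies outside the support of $\vfi_\eps$ for small $\eps$. By dominated convergence,
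$$
\lim_{\eps\to0}\langle\pi^c(g)\vfi_\eps,\vfi_\eps\rangle=\langle\pi_0(g)\vfi,\vfi\rangle .
$$
As the convergence is bounded, it also holds for the associated positive functionals on $C^*(M)$. So the kernel of $\pi^c$ in $C^*(M)$ annihilates $\vfi$. Such vectors $\vfi$ form a total set when the chart varies.

(ii) The orbits are locally closed, hence countably separated. Disintegration along the orbits expresses $\pi^c$ as a direct integral of the representations $\ind_{M_y}^Mc_y$ (see \cite{Ma}).

(iii) The map $\m\to T_{y'}\mathcal Y$ has constant rank for $y'$ near $y$. Every $Y\in\m_y$ therefore extends to a smooth family $Y(y')\in\m_{y'}$. Differentiating $Y(y')y'=0$ at $y$ shows that $Y$ maps $T_y\mathcal Y$ into $\m y$. Thus $\m_y$ acts trivially on $N_y$.

(iv) Split a Jordan--H\"older series of $V$ linearly, and rescale the summands by successive powers of $\eps$. This gives conjugates of the representation $V$ which converge to $V^{\rm ss}$, and we conclude as in (i).
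\end{proof}

\section{Tempered representations and abelian normal subgroups}
\label{S-Mackey}

Induction preserves temperedness. In the setting of Mackey's little group method there is a converse, which holds for every orbit and not only for almost every one. The proof adapts the usual argument showing that a group with an amenable action on a compact space is exact (see \cite{KW} and \cite{AD}).

\begin{proposition}
\label{Pro-Mackey}
Let $A$ be an abelian unipotent normal subgroup of an algebraic group $G$, let $\theta$ be a unitary character of $A$, and let $G'$ be its stabilizer in $G$. Let $\sigma$ be a unitary representation of $G'$ in which $A$ acts by $\theta$. If $\ind_{G'}^G\sigma$ is tempered, then $\sigma\prec\ind_A^{G'}\theta$.
\end{proposition}

\begin{proof}
Embed $G/A$ as a closed subgroup of $\Gamma=GL_n(k)$. Let $P$ be the triangular subgroup of $\Gamma$. Then $G$ acts on the compact space $\Omega=\Gamma/P$, and $A$ acts trivially. Call a unitary representation of $G$, or of $G'$, \emph{covariant} if its Hilbert space carries a unital representation of $C(\Omega)$ which is equivariant for this action.

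\step{First step:} The representation $\pi=\ind_{G'}^G\sigma$ is contained in a covariant representation $\Pi$ of $G$.

The regular representation is covariant, by means of an orbit map $G\to\Omega$. Hence the kernel of the natural homomorphism from $C^*(G)$ to the full crossed product $C(\Omega)\rtimes G$ lies in the kernel of $\la_G$. Being tempered, $\pi$ defines a representation of the image of $C^*(G)$. By \cite[2.10.2]{Di}, it extends to a representation of $C(\Omega)\rtimes G$ on a larger Hilbert space.

\step{Second step:} The representation $\sigma$ is contained in a covariant representation $\Sigma$ of $G'$ in which $A$ acts by $\theta$.

Let $E$ be the spectral measure of $\Pi|_A$ on $\widehat A$. It commutes with $C(\Omega)$, since $A$ acts trivially on $\Omega$. The range of $E(G\theta)$ is invariant under $G$ and $C(\Omega)$ and contains the space of $\pi$, so we may assume that it is the whole space. Then $E$ is a system of imprimitivity based on $G\theta\cong G/G'$ which commutes with $C(\Omega)$. By the imprimitivity theorem for covariant representations \cite{Gr}, $\Pi$ is induced from a covariant representation $\Sigma$ of $G'$, with $E$ as its canonical system of imprimitivity. By the definition of $E$, the group $A$ acts in $\Sigma$ by $\theta$. The inclusion of $\pi$ in $\Pi$ respects the spectral measures of $A$, so it comes from an inclusion of $\sigma$ in $\Sigma$.

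\step{Third step:} We have $\Sigma\prec\Sigma\otimes\la_{G'/A}$.

As $P$ is amenable, there is a sequence of unit vectors $v_i\in L^2(\Gamma)$ which are asymptotically invariant under $P$, uniformly on compact sets. Let $s:\Omega\to\Gamma$ be a Borel section with relatively compact image, and set $e_i(w)=\la_\Gamma(s(w))v_i$. Then $\Vert e_i(gw)-\la_\Gamma(g)e_i(w)\Vert$ tends to $0$, uniformly for $w\in\Omega$ and $g$ in a compact set. Disintegrate the space of $\Sigma$ over $\Omega$. The isometries $\zeta\mapsto(w\mapsto\zeta(w)\otimes e_i(w))$ asymptotically intertwine $\Sigma$ with $\Sigma\otimes\la_\Gamma$. Since the restriction of $\la_\Gamma$ to $G'/A$ is a multiple of $\la_{G'/A}$, the assertion follows.

\medskip
It remains to note that $\Sigma\otimes\la_{G'/A}=\ind_A^{G'}(\Sigma|_A)$ is a multiple of $\ind_A^{G'}\theta$.
\end{proof}

\section{A canonical ideal in the stabilizer of a linear form}
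\label{S-Ideal}

Fix $\eta\in\g^*$. For a subspace $E$ of $\g$, let $E^\eta$ be its orthogonal with respect to the alternating form $\eta([\cdot,\cdot])$, whose radical is $\g_\eta$. For an algebraic subalgebra $\m$, we write $\n(\eta|\m)$ for the ideal attached to the pair $(\m,\eta|_\m)$.

A unipotent ideal $\fb$ of $\g$ contained in $\g_\eta$ lies in every $\fu_i$, and hence in $\n(\eta)$. If moreover $\eta$ vanishes on $\fb$, then the sequence attached to the induced form $\overline\eta$ on $\g/\fb$ is $(\g_i/\fb)_i$, so that
\begin{equation}
\label{E-Quot}
\n(\overline\eta)=\n(\eta)/\fb .
\end{equation}

\begin{lemma}
\label{Lem-Ideal}
Assume that $\g=\m+\fb$, where $\m$ is an algebraic subalgebra and $\fb$ is a unipotent ideal contained in $\g_\eta$. Then $\n(\eta)\cap\m=\n(\eta|\m)$.
\end{lemma}

\begin{proof}
Let $(\m_i)_i$ be the sequence attached to $\eta|_\m$, and $\fv_i$ the unipotent radical of $\m_i$. If $\g_i=\m_i+\fb$, then $\fu_i=\fv_i+\fb$; since $\fb\subset\g_\eta$, this gives $\g_{i+1}=\m_{i+1}+\fb$. Hence $\fu_\infty=\fv_\infty+\fb$. By the remark above, $\m\cap\fb\subset\fv_\infty$, so $\fu_\infty\cap\m=\fv_\infty$. Finally, $\g_\eta\cap\m$ is the stabilizer of $\eta|_\m$ in $\m$.
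\end{proof}

The definition of $\n(\eta)$ uses the whole unipotent radical at each stage. We now show that one may begin with any unipotent ideal.

\begin{proposition}
\label{Pro-Ideal}
Let $\fv$ be a unipotent ideal of $\g$ and $\g'=\fv^\eta$. Then
$$
\n(\eta|\g')\cap\g_\eta=\n(\eta).
$$
\end{proposition}

\begin{proof}
If $\fv$ is the unipotent radical $\fu$ of $\g$, then $\g'=\g_1$ and the formula holds by definition. It is also clear if $\g'=\g$. We assume that $\g'\neq\g$ and argue by induction on $\dim\g$.

Let $\g''$ be the orthogonal in $\g'$ of the unipotent ideal $\fu\cap\g'$ of $\g'$, and set $\fb=\fv\cap\g'$. Since $\fv^\eta$ contains $\g_\eta$, we have $(\fu\cap\fv^\eta)^\eta=\fu^\eta+\fv$. Since $\fu^\eta\subset\fv^\eta$, it follows that
$$
\g''=\fv^\eta\cap(\fu^\eta+\fv)=\g_1+\fb .
$$
Here $\fb$ is a unipotent ideal of $\g''$ and $\eta([\g'',\fb])=0$. We apply in turn the induction hypothesis to $\g'$, Lemma~\ref{Lem-Ideal} to $\g''$, and the case $\fv=\fu$. As $\g_\eta$ lies in $\g_1$ and stabilizes $\eta|_{\g'}$, we obtain
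$$
\n(\eta|\g')\cap\g_\eta=\n(\eta|\g'')\cap\g_\eta=\n(\eta|\g_1)\cap\g_\eta=\n(\eta),
$$
as required.
\end{proof}

\begin{corollary}
\label{Cor-Ideal}
Let $A$ be an abelian unipotent normal subgroup of $G$ and $\g'=\fa^\eta$. On the cocharacters of $G_\eta$, we have
$$
\rho_{\g'}+\rho_{\n(\eta|\g')}=\rho_\g+\rho_{\n(\eta)} .
$$
\end{corollary}

\begin{proof}
The stabilizer of $\eta|_{\g'}$ in $\g'$ is $\g_\eta+\fa$, and $\fa\subset\n(\eta|\g')$. By Proposition~\ref{Pro-Ideal}, the quotient $\n(\eta|\g')/\n(\eta)$ is thus isomorphic to $\fa/(\fa\cap\g_\eta)$. The form $\eta([\cdot,\cdot])$ puts the latter space in duality with $\g/\g'$.
\end{proof}

\section{Integrals of Harish-Chandra's function over algebraic subgroups}
\label{S-HC}

Let $L$ be a connected reductive group, $T$ a maximal split torus, and $\Xi_L$ Harish-Chandra's spherical function. Set $\ell(g)=1+\log\max(\Vert g\Vert,\Vert g^{-1}\Vert)$, for some faithful representation. We use the following classical facts (see \cite{HC}, \cite{Wa}, and \cite[Section 1.5]{BP1}; for $k=\mathbf C$, restrict scalars to $\mathbf R$).
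\begin{itemize}
\item[(H1)] The function $\Xi_L$ is slowly varying, and $\Theta_\fl^{1/2}\ll\Xi_L\ll\Theta_\fl^{1/2}\ell^{\,d}$ on $T$ for some $d$. If $L$ is semisimple, then $\Xi_L\in L^{2+\eps}(L)$ and $\Xi_L^\eps\ll\ell^{-d}$ for all $\eps,d>0$.
\item[(H2)] (Cartan decomposition) We have $L=CTC$ for a compact set $C$, and
$\int_L\Phi\ll\int_T\Phi\,\Theta_\fl^{-1}$ for every slowly varying function $\Phi\geq0$.
\item[(H3)] (Harish-Chandra's convergence theorem) Let $Q=MU_Q$ be a parabolic subgroup and $\delta_Q(m)=|\det\Ad(m)|_{\fu_Q}|$. For every $d$ there is $d'$ such that
$$
\delta_Q(m)^{1/2}\int_{U_Q}\Xi_L(mu)\ell(mu)^{-d'}du\ll\Xi_M(m)\ell(m)^{-d},\qquad m\in M.
$$
\end{itemize}
We also need two estimates, valid for a fixed compact set $C$ and all $g\in L$:
\begin{equation}
\label{E-Vol}
\vol(C\cap gCg^{-1})\ll\Xi_L(g)^2,
\end{equation}
\begin{equation}
\label{E-Herz}
\Vert\la_L(1_C)^*\la_L(g)\la_L(1_C)\Vert\ll\Xi_L(g).
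\end{equation}
For (\ref{E-Vol}), we may take $g\in T$. By a covering argument, we may also take for $C$ a small neighbourhood of $e$. In the coordinates of the big Bruhat cell, the volume is then $\ll\Theta_\fl(g)$. The bound (\ref{E-Herz}) follows from (H1) and Herz's formula $\Vert\la_L(\nu)\Vert=\int\Xi_L\,d\nu$, which holds for positive measures $\nu$ bi-invariant under the maximal compact subgroup defining $\Xi_L$ (see \cite{He}, \cite{CHH}).

For an algebraic group $H=R\ltimes U_H$, set $\delta_H(r)=|\det\Ad(r)|_{\fu_H}|$. The measure
$$
d_sh=\delta_H(r)^{1/2}\,dr\,du,\qquad h=ru,
$$
is the geometric mean of a left and a right Haar measure. Integrals of $\Xi_L$ over $H$ are a familiar test for temperedness (see \cite{BP2}, and compare \cite{BL}). The difficulty in the next lemma lies in the unipotent radical of $H$. As in \cite{BK2}, we place $H$ inside a suitable parabolic subgroup.

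\begin{lemma}
\label{Lem-Integral}
Let $L$ be a connected semisimple group, $H$ a connected algebraic subgroup, and $E$ an algebraic representation of $H$. Assume that $2\rho_\h\leq\rho_\fl+\rho_E$ on the cocharacters of $H$. Then, for every $\eps>0$,
$$
\int_H\Xi_L(h)^{1+\eps}\,\Theta_E(h)^{1/2}\,d_sh<\infty .
$$
\end{lemma}

\begin{proof}
By the theorem of Borel and Tits \cite{BT}, there is a parabolic subgroup $Q$ of $L$ with $H\subset Q$ and $U_H\subset U_Q$. Choose a Levi factor $M$ of $Q$ containing $R$, and let $S$ be a maximal split torus of $R$. Set
$$
\Phi(r)=\delta_H(r)^{1/2}\int_{U_H}\Xi_L(ru)^{1+\eps}du,\qquad r\in R.
$$
This function is slowly varying, since $R$ normalizes $U_H$.

\medskip\noindent
\textbf{Claim:} For every $d$, we have $\Phi\ll\Theta_\m^{1/2}\,\Theta_{\fu_Q/\fu_H}\,\ell^{-d}$ on $S$.
\medskip

A proper subalgebra of a nilpotent Lie algebra is smaller than its normalizer. So there are weight vectors $Y_1,\dots,Y_p$ for $S$, with weights $\alpha_1,\dots,\alpha_p$, and a chain of groups
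$$
U_H=U_0\subset U_1\subset\dots\subset U_p=U_Q,\qquad U_j=\exp(kY_j)\ltimes U_{j-1}.
$$
Both maps $(t,u)\mapsto\exp(tY_j)u$ and $(t,u)\mapsto u\exp(tY_j)$ carry the product measure on $k\times U_{j-1}$ to the Haar measure of $U_j$.

Fix $a\in S$. At the $j$-th stage, we use the first map if $|\alpha_j(a)|\leq1$ and the second one otherwise. The result is a measure preserving bijection
$$
k^p\times U_H\to U_Q,\qquad(t,u)\mapsto x(t)\,u\,y(t),
$$
where $x(t)$ is a product of the factors $\exp(t_jY_j)$ with $|\alpha_j(a)|\leq1$, and $y(t)$ is a product of the others. On the box $|t_j|\leq\max(1,|\alpha_j(a)|^{-1})$, the elements $ax(t)a^{-1}$ and $y(t)$ stay in a compact set independent of $a$. There we have $\Xi_L(ax(t)uy(t))\asymp\Xi_L(au)$. Consequently,
$$
\prod_j\max(1,|\alpha_j(a)|^{-1})\int_{U_H}\Xi_L(au)^{1+\eps}du\ \ll\ \int_{U_Q}\Xi_L(au)^{1+\eps}du .
$$
By (H1) and (H3), the right-hand side is $\ll\delta_Q(a)^{-1/2}\Theta_\m(a)^{1/2}\ell(a)^{-d}$ for every $d$. Since $\delta_Q=\delta_H\prod_j|\alpha_j|$ on $S$, the claim follows from (\ref{E-Theta}).

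On $S$ we have $\Theta_\fl\asymp\Theta_\m\Theta_{\fu_Q}^2$ and $\Theta_\h\asymp\Theta_\fr\Theta_{\fu_H}$. Using (\ref{E-Triang}), then (H2) for $R$, and then the claim, we bound the integral of the lemma by a multiple of
$$
\int_S\Phi\,\Theta_E^{1/2}\Theta_\fr^{-1}\ \ll\ \int_S\Theta_\fl^{1/2}\Theta_E^{1/2}\Theta_\h^{-1}\,\ell^{-d}.
$$
By homogeneity and continuity, the inequality $2\rho_\h\leq\rho_\fl+\rho_E$ holds on the real span of the cocharacters of $S$. Hence $\Theta_\fl^{1/2}\Theta_E^{1/2}\Theta_\h^{-1}$ is bounded on $S$, and the last integral converges for large $d$.
\end{proof}

\begin{proposition}
\label{Pro-Red}
Let $L$ be a reductive group, not necessarily connected, and $\wt L\to L$ a topological central extension with finite kernel. Let $H$ be an algebraic subgroup of $L$, with inverse image $\wt H$, and $E$ an algebraic representation of $H$ with $2\rho_\h\leq\rho_\fl+\rho_E$ on the cocharacters of $H$. Let $\tau$ be a unitary representation of $\wt H$ such that, for each $v$ in a dense set of vectors,
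$$
|\langle\tau(h)v,v\rangle|\ll\Theta_E(h)^{1/2},\qquad h\in\wt H.
$$
Then $\sigma=\ind_{\wt H}^{\wt L}\tau$ is tempered.
\end{proposition}

\begin{proof}
Let $S$ be the derived group of the identity component of $L$. By (T3), it suffices to treat $\sigma|_{\wt S}$, which is a direct integral of conjugates of $\ind_{\wt H\cap\wt S}^{\wt S}\tau$. The cocharacters of $H\cap S$ act trivially on $\fl/\fs$ and on $\h/(\h\cap\fs)$, so the hypothesis passes to the pair $(S,H\cap S)$. We may thus assume that $L$ is connected and semisimple. We may also assume that $H$ is connected, since $\tau$ is contained in the representation induced by its restriction to any subgroup of finite index.

For $v$ as in the statement and $\vfi\in C_c(\wt L)$, set
$$
\zeta(x)=\int_{\wt H}\vfi(xh)\tau(h)v\,d_sh .
$$
These vectors form a total subset of the space of $\sigma$, and
$$
\langle\sigma(g)\zeta,\zeta\rangle=\int_{\wt H}\left(\int_{\wt L}\vfi(g^{-1}xh)\overline{\vfi(x)}\,dx\right)\langle\tau(h)v,v\rangle\,d_sh .
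$$
Let $C$ be the support of $\vfi$. The inner integral vanishes unless $h\in C^{-1}gC$, and then $\Xi_L(h)\asymp\Xi_L(g)$. It is taken over $C\cap gCh^{-1}$, which lies in a translate of $CC^{-1}\cap gCC^{-1}g^{-1}$. So it is $\ll\Xi_L(g)^2$, by (\ref{E-Vol}). For every $\eps>0$, we obtain
$$
|\langle\sigma(g)\zeta,\zeta\rangle|\ll\Xi_L(g)^{1-\eps}\int_H\Xi_L(h)^{1+\eps}\Theta_E(h)^{1/2}d_sh .
$$
The integral is finite by Lemma~\ref{Lem-Integral}. Now (H1) and (T4) show that $\sigma$ is tempered.
\end{proof}

\section{Decay of the metaplectic representation}
\label{S-Meta}

Let $U$ be the Heisenberg group of a symplectic space $W$ over $k$, with centre $Z$; the case $W=0$ is allowed. Let $\omega$ be the irreducible unitary representation of $U$ with a given non-trivial central character. By \cite{We}, it extends to $\wt{Sp}(W)\ltimes U$ for a two-fold cover $\wt{Sp}(W)$ of the symplectic group. We need the decay estimate of \cite{HM} in the following form.

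\begin{lemma}
\label{Lem-Meta}
Let $\alpha$ be an algebraic automorphism of $U$ which is trivial on $Z$ and induces $g\in Sp(W)$. Let $T$ be a unitary operator with $T\omega(u)T^{-1}=\omega(\alpha(u))$ for all $u\in U$. Then, with constants independent of $\alpha$:
\begin{itemize}
\item[(i)] $|\langle Tv,v\rangle|\ll\Theta_W(g)^{1/2}$ for every smooth vector $v$ of $\omega$;
\item[(ii)] $\Vert\omega(\vfi)^*T\omega(\vfi')\Vert\ll\Theta_W(g)^{1/2}$, uniformly for $\vfi,\vfi'\in C_c(U)$ bounded by $1$ and supported in a fixed compact set.
\end{itemize}
\end{lemma}

\begin{proof}
For a suitable Haar measure, the Weyl transform
$$
b\mapsto{\rm Op}(b)=\int_Wb(w)\omega(\exp w)\,dw
$$
extends to an isometry from $L^2(W)$ onto the Hilbert--Schmidt operators. We have $T\,{\rm Op}(b)T^{-1}={\rm Op}(b_1)$ with $|b_1(w)|=|b(g^{-1}w)|$. If $b$ and $b'$ are bounded and rapidly decreasing, it follows that
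$$
\left|\Tr\left(T\,{\rm Op}(b)T^{-1}{\rm Op}(b')^*\right)\right|\leq\int_W|b(g^{-1}w)b'(w)|\,dw\ll\Theta_W(g).
$$
For the last inequality, fix $t$ with $|t|>1$ and a ball $B$, and dominate $|b|$ and $|b'|$ by $\sum_{j\geq0}c_j1_{t^jB}$, where $c_j$ decreases faster than any geometric sequence.

To get (i), take for both operators the projection onto $\mathbf Cv$; its symbol is a matrix coefficient of $v$, hence a Schwartz--Bruhat function. To get (ii), take the operators $\omega(\vfi')\omega(\vfi')^*$ and $\omega(\vfi)\omega(\vfi)^*$, whose symbols are bounded and compactly supported. The trace is then the square of the Hilbert--Schmidt norm of $\omega(\vfi)^*T\omega(\vfi')$.
\end{proof}

\section{Proof of Theorem~\ref{Theo2}: triples of Jacobi type}
\label{S-Jacobi}

Let $\mathcal T=(G,H,\chi)$ be a triple as in Theorem~\ref{Theo2}. A pair $(\eta,\ga)$ is \emph{admissible} for $\mathcal T$ if $\eta\in\g^*$ extends $f_\chi$ and $\ga$ is a cocharacter of $H$ fixing $\eta$. For such a pair, set
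$$
D_{\mathcal T}(\eta,\ga)=\rho_\g(\ga)+\rho_{\n(\eta)}(\ga)-2\rho_\h(\ga).
$$
We are going to prove that every triple has the following two properties. As in \cite{BK2}, an auxiliary module is carried along for the sake of the induction.
\begin{itemize}
\item[(S)] If $D_{\mathcal T}\geq0$ on all admissible pairs, then $\ind_H^G\chi$ is tempered.
\item[(N)] If $V$ is an algebraic representation of $H$ and $\ind_H^G(\chi\otimes L^2(V))$ is tempered, then $D_{\mathcal T}(\eta,\ga)+2\rho_V(\ga)\geq0$ for all admissible pairs $(\eta,\ga)$.
\end{itemize}
By Lemma~\ref{Lem-Orbits}(iv), it is enough to prove (N) when $U_H$ acts trivially on $V$.

We say that $\mathcal T$ is \emph{of Jacobi type} if the unipotent radical $U$ of $G$ is a Heisenberg group, its centre $Z$ is central in $G$ and contained in $H$, and $\chi|_Z$ is non-trivial.

\begin{proposition}
\label{Pro-Jacobi}
Properties (S) and (N) hold if $\mathcal T$ is of Jacobi type, and also if $G$ is reductive.
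\end{proposition}

\begin{proof}
If $G$ is reductive, we replace $\mathcal T$ by $(G\times k,H\times k,\chi\otimes\psi)$. This affects neither temperedness nor the values of $D_{\mathcal T}$. So let $\mathcal T$ be of Jacobi type.

Any $\eta$ extending $f_\chi$ is non-zero on $\z$. Hence $\g=\g_1+\fu$ and $\g_1\cap\fu=\z$, which gives $\n(\eta)=\z$ and
$$
D_{\mathcal T}(\eta,\ga)=\rho_\g(\ga)-2\rho_\h(\ga).
$$
Every cocharacter $\ga$ of $H$ belongs to an admissible pair: take for $\eta$ the component of weight zero of any extension of $f_\chi$.

Write $G=L\ltimes U$ and $W=U/Z$. The representation $\omega$ of $U$ with central character $\chi|_Z$ extends to $\wt G=\wt L\ltimes U$, where $\wt L$ is the two-fold cover of $L$ pulled back from $\wt{Sp}(W)$. The representation
$$
\Pi=\omega\otimes\la_{\wt L}=\ind_U^{\wt G}(\omega|_U)
$$
is tempered, because $U$ is amenable.

\step{First step:} Property (S) holds.

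Write $HU=H_1\ltimes U$ with $H_1\subset L$, and let $\tau=\ind_H^{HU}\chi$. The restriction of $\tau$ to $U$ is a multiple of $\omega$. Therefore $\tau=\omega\otimes\tau_1$ for a unitary representation $\tau_1$ of $\wt H_1$ on a multiplicity space $\mathcal M$, and
\begin{equation}
\label{E-Tensor}
\ind_H^G\chi=\omega\otimes\ind_{\wt H_1}^{\wt L}\tau_1
\end{equation}
as representations of $\wt G$. Let us estimate the coefficients of $\tau_1$.

Set $J=H\cap U$. Its commutator group is an algebraic subgroup of $Z$ on which $\chi$ is trivial. So $J$ is abelian and $I=J/Z$ is isotropic in $W$. Let $U^\sharp$ be the inverse image in $U$ of the symplectic orthogonal $I^\perp$, and let $J_0=\exp(\mathfrak j\cap\ker f_\chi)$. Then $U^\sharp/J_0$ is a Heisenberg group with symplectic space $E=I^\perp/I$. The group $H$ acts on it by automorphisms which are trivial on the centre.

The space of $\tau$ is that of $\ind_J^U\chi$, and $h\in H$ acts on it by $F\mapsto F(h^{-1}\cdot h)$, up to a scalar. Right translations by $U^\sharp$ commute with $\tau(U)$, so they define a representation $\omega_1$ of $U^\sharp/J_0$ on $\mathcal M$. This representation is irreducible. Indeed, under left and right translations we have $\ind_J^{U^\sharp}\chi=\omega^\sharp\otimes\overline{\omega^\sharp}$, where $\omega^\sharp$ is the irreducible representation of $U^\sharp/J_0$ with central character $\chi$. Since $\ind_{U^\sharp}^U\omega^\sharp=\omega$, we get $\omega_1=\overline{\omega^\sharp}$.

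For $h\in H$, the operator $\tau(h)$ conjugates the right translation by $y\in U^\sharp$ into the right translation by $hyh^{-1}$. Hence $\tau_1$ implements on $\omega_1$ the action of $H$ on $U^\sharp/J_0$. By Lemma~\ref{Lem-Meta}(i),
$$
|\langle\tau_1(h)v,v\rangle|\ll\Theta_E(h)^{1/2},\qquad h\in\wt H_1,
$$
for every smooth vector $v$ of $\omega_1$.

The cocharacters of $H_1\cong H/J$ lift to $H$, and on the cocharacters of $H$ we have
$$
\rho_\h=\rho_{\h_1}+\rho_I,\qquad\rho_\g=\rho_\fl+2\rho_I+\rho_E .
$$
So the assumption $2\rho_\h\leq\rho_\g$ means that $2\rho_{\h_1}\leq\rho_\fl+\rho_E$. By Proposition~\ref{Pro-Red}, the second factor in (\ref{E-Tensor}) is a tempered representation of $\wt L$. Hence $\ind_H^G\chi\prec\Pi$, and $\ind_H^G\chi$ is tempered by (T2).

\medskip
We turn to (N). Assume that $\pi=\ind_H^G(\chi\otimes L^2(V))$ is tempered, with $U_H$ acting trivially on $V$. Let $\ga$ be a cocharacter of $H$, and choose the Levi subgroup $L$ so that it contains the image of $\ga$. Fix $t\in k$ with $|t|>1$ and set $a=\ga(t)$.

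\step{Second step:} There is $d$ such that, for every smooth vector $\zeta$ of $\pi$,
\begin{equation}
\label{E-Upper}
|\langle\pi(a^n)\zeta,\zeta\rangle|\ll n^d\,|t|^{-n\rho_\g(\ga)/2},\qquad n\geq1.
\end{equation}

Proposition~\ref{Pro-Mackey}, applied with $A=Z$, gives $\pi\prec\ind_Z^G(\chi|_Z)$. The latter representation is a multiple of $\ind_U^G\omega$, so $\pi\prec\Pi$. Restricting this relation to the identity component, we may assume in this step that $L$ is connected.

For $\vfi\in C_c(\wt G)$, set $\vfi_l(u)=\vfi(ul)$. For $\vfi,\vfi'\in C_c(\wt G)$ and $g\in\wt L$, the operator $\Pi(\vfi)^*\Pi(g)\Pi(\vfi')$ equals
$$
\int_{\wt L}\int_{\wt L}\left(\omega(l)^{-1}\omega(\vfi_l)^*\omega(g)\omega(\vfi'_{l'})\omega(l')\right)\otimes\la_{\wt L}(l^{-1}gl')\,dl\,dl'.
$$
The variables $l,l'$ range over a fixed compact set, and the first tensor factor has norm $\ll\Theta_W(g)^{1/2}$ by Lemma~\ref{Lem-Meta}(ii). View the space of $\Pi$ as a space of vector-valued functions on $\wt L$ and take norms pointwise. Together with (\ref{E-Herz}), this gives
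$$
\Vert\pi(\vfi)^*\pi(g)\pi(\vfi')\Vert\leq\Vert\Pi(\vfi)^*\Pi(g)\Pi(\vfi')\Vert\ll\Theta_W(g)^{1/2}\,\Xi_L(g).
$$
Every smooth vector is a finite sum of vectors $\pi(\vfi)\zeta'$. This is the Dixmier--Malliavin theorem \cite{DM} if $k$ is archimedean, and it is obvious otherwise. Since $\rho_\g=\rho_\fl+\rho_W$, the bound (\ref{E-Upper}) follows from (H1) and (\ref{E-Theta}).

\step{Third step:} There is a smooth vector $\zeta$ of $\pi$ such that
\begin{equation}
\label{E-Lower}
|\langle\pi(a^n)\zeta,\zeta\rangle|\gg|t|^{-n(\rho_{\g/\h}(\ga)+\rho_V(\ga))},\qquad n\geq1.
\end{equation}

We localize near the base point of $G/H$, as in \cite{BK2}; because of $\chi$, we must also rule out cancellations. Let $\q$ be a $\ga$-stable complement of $\h$ in $\g$, and $B$ a neighbourhood of $0$ in $\q$ on which $Y\mapsto\exp(Y)H$ is a chart. We claim that there is a smaller neighbourhood $B_1$ such that, for $Y,Y'\in B_1$ and $n\geq1$,
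\begin{equation}
\label{E-Return}
a^{-n}\exp(Y)H=\exp(Y')H\quad\Longrightarrow\quad Y'=\Ad(a)^{-n}Y .
\end{equation}

By Chevalley's theorem, $G/H$ embeds equivariantly as a locally closed submanifold of a projective space. The base point is the origin of a $\ga$-stable affine chart, on which $\ga$ acts linearly. Equip this chart with the supremum norm in a basis of eigenvectors. If $y$ and $a^{-n}y$ have norm at most $\eps$, then so has $a^{-j}y$ for $0\leq j\leq n$. Choose $\eps$ so small that all points of $G/H$ with norm at most $\eps$ lie in $\exp(B\cap\Ad(a)B)H$. Then choose $B_1$ so that the points of $\exp(B_1)H$ have norm at most $\eps$. Under the hypothesis of (\ref{E-Return}), we can write $a^{-j}\exp(Y)H=\exp(Y_j)H$ with $Y_j\in B\cap\Ad(a)B$ for $0\leq j\leq n$. Injectivity of the chart gives $Y_{j+1}=\Ad(a)^{-1}Y_j$, which proves (\ref{E-Return}).

Take non-negative functions $\vfi\in C_c^\infty(B_1)$ and $v\in C_c^\infty(V)$, both equal to $1$ near $0$. Let $\zeta$ be the smooth vector of $\pi$ supported in $\exp(B_1)H$ with $\zeta(\exp Y)=\vfi(Y)v$. By (\ref{E-Return}),
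$$
\langle\pi(a^n)\zeta,\zeta\rangle=\chi(a)^n\,\langle a^nv,v\rangle\,|{\det}_\q a|^{-n/2}\int_{B_1}\vfi(\Ad(a)^{-n}Y)\vfi(Y)\,j(Y)\,dY,
$$
where $j$ is the positive continuous Jacobian of the chart. The modulus of this expression is $\gg\Theta_V(a^n)\Theta_\q(a^n)$, which is (\ref{E-Lower}).

\medskip
Comparing (\ref{E-Upper}) and (\ref{E-Lower}), we find that $\rho_\g\leq2\rho_{\g/\h}+2\rho_V$ at $\ga$. This is the inequality in (N).
\end{proof}

\section{Proofs of Theorems~\ref{Theo1} and~\ref{Theo2}: the general case}
\label{S-End}

We now establish (S) and (N) for an arbitrary triple $\mathcal T=(G,H,\chi)$, by induction on $\dim G$. In view of Proposition~\ref{Pro-Jacobi}, we may assume that the unipotent radical $U$ of $G$ is non-trivial.

\step{First step:} Construction of the reduced triples.

If $G$ has an abelian unipotent normal subgroup of dimension at least $2$, let $A$ be one. Otherwise, the centre of $U$ has dimension $1$. Moreover, $U$ then has class at most $2$, since in class $c\geq3$ the $(c-1)$-th term of the lower central series is abelian and has dimension at least $2$. So $U$ is a Heisenberg group, and in this case we let $A$ be its centre.

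Consider the $H$-stable affine space
$$
\mathcal Y=\{\xi\in\fa^*\ :\ \xi=f_\chi\text{ on }\fa\cap\h\}.
$$
For $\xi\in\mathcal Y$, let $G_\xi$ and $H_\xi$ be its stabilizers in $G$ and $H$. Set
$$
H'=H_\xi A,\qquad\chi'(h\exp Y)=\chi(h)\psi(\xi(Y)),\qquad A_0=\exp(\ker\xi).
$$
Then $\chi'$ is a character of $H'$, and $f_{\chi'}$ restricts to $f_\chi$ on $\h_\xi$ and to $\xi$ on $\fa$. The group $A_0$ is normal in $G_\xi$, and $A/A_0$ is central in $G_\xi/A_0$. We define
$$
\mathcal T_\xi=(G_\xi/A_0,\ H'/A_0,\ \chi').
$$
If $\dim G_\xi/A_0=\dim G$, then $\dim A=1$, $\xi\neq0$, and $G_\xi$ has the unipotent radical $U$; so $\mathcal T_\xi$ is of Jacobi type. Hence every $\mathcal T_\xi$ satisfies (S) and (N), either by the induction hypothesis or by Proposition~\ref{Pro-Jacobi}.

Let $HA$ act on $\mathcal Y$ by the coadjoint action, for which $A$ acts trivially. The Fourier transform along $A/(A\cap H)$ identifies $\ind_H^{HA}\chi$ with the representation $\pi^c$ of Section~\ref{S-Orbits}, for the cocycle
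$$
c(\exp(Y)h,\xi)=\chi(h)\,\psi((h\xi)(Y)),\qquad Y\in\fa,\ h\in H.
$$
The stabilizer of $\xi$ is $H'$, and $c_\xi=\chi'$. Let $N_\xi$ be the normal space at $\xi$.

\step{Second step:} Comparison of the inequalities.

Let $(\eta,\ga)$ be admissible for $\mathcal T$ and set $\xi=\eta|_\fa$. Then $\xi\in\mathcal Y$, and $(\eta,\ga)$ induces an admissible pair $(\overline\eta,\overline\ga)$ for $\mathcal T_\xi$. We claim that
\begin{equation}
\label{E-Defect}
D_{\mathcal T}(\eta,\ga)=D_{\mathcal T_\xi}(\overline\eta,\overline\ga)+2\rho_{N_\xi}(\ga).
\end{equation}
By (\ref{E-Quot}), the contributions of $\fa_0$ to $D_{\mathcal T_\xi}$ cancel out. Since $\g_\xi=\fa^\eta$, Corollary~\ref{Cor-Ideal} gives, at $\ga$,
$$
D_{\mathcal T_\xi}(\overline\eta,\overline\ga)=\rho_{\g_\xi}+\rho_{\n(\eta|\g_\xi)}-2\rho_{\h'}=\rho_\g+\rho_{\n(\eta)}-2\rho_{\h'}.
$$
The tangent space of $\mathcal Y$ is dual to $\fa/(\fa\cap\h)$, and that of the orbit of $\xi$ is $\h/\h_\xi$. Therefore
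$$
\rho_{\h'}=\rho_{\h_\xi}+\rho_{\fa/(\fa\cap\h)}=\rho_{\h_\xi}+\rho_{\h/\h_\xi}+\rho_{N_\xi}=\rho_\h+\rho_{N_\xi},
$$
which proves (\ref{E-Defect}).

For a given $\xi\in\mathcal Y$, every admissible pair $(\overline\eta,\overline\ga)$ for $\mathcal T_\xi$ arises in this way. Indeed, $H'/A_0$ is the product of the image of $H_\xi$ with a central unipotent group, so $\overline\ga$ lifts to a cocharacter $\ga$ of $H_\xi$. The forms $\overline\eta$ on $\g_\xi$ and $f_\chi$ on $\h$ are $\ga$-invariant and agree on $\g_\xi\cap\h=\h_\xi$. They have a common $\ga$-invariant extension $\eta$ to $\g$.

\step{Third step:} Property (S) holds for $\mathcal T$.

Assume that $D_{\mathcal T}\geq0$, and let $\xi$ be a regular point of $\mathcal Y$. By Lemma~\ref{Lem-Orbits}(iii) and the second step, $D_{\mathcal T_\xi}\geq0$. Property (S) for $\mathcal T_\xi$ and (T2) show that $\ind_{H'}^{G_\xi}\chi'$ is tempered. So is $\ind_{H'}^G\chi'$, by (T1). By Lemma~\ref{Lem-Orbits}(ii), the representation $\ind_H^G\chi=\ind_{HA}^G\pi^c$ is weakly contained in the direct sum of these representations over all regular $\xi$. Hence it is tempered.

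\step{Fourth step:} Property (N) holds for $\mathcal T$.

Assume that $\pi=\ind_H^G(\chi\otimes L^2(V))$ is tempered, with $U_H$ acting trivially on $V$. As $A\cap H\subset U_H$, we can extend $V$ to $HA$ by letting $A$ act trivially. Then $\pi=\ind_{HA}^G(\pi^c\otimes L^2(V))$. Let $(\eta,\ga)$ be admissible, set $\xi=\eta|_\fa$, and consider
$$
\sigma=\ind_{H'}^{G_\xi}\left(\chi'\otimes L^2(N_\xi\oplus V)\right).
$$
By Lemma~\ref{Lem-Orbits}(i), we have $\ind_{G_\xi}^G\sigma\prec\pi$, so $\ind_{G_\xi}^G\sigma$ is tempered. The group $A$ acts in $\sigma$ by the character $\theta=\chi'|_A$, whose stabilizer is $G_\xi$. Proposition~\ref{Pro-Mackey} yields $\sigma\prec\ind_A^{G_\xi}\theta$. Both sides are representations of $G_\xi/A_0$, and the right-hand side is induced from an abelian subgroup. Thus $\sigma$ is a tempered representation of $G_\xi/A_0$. Property (N) for $\mathcal T_\xi$ and (\ref{E-Defect}) now give
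$$
D_{\mathcal T}(\eta,\ga)+2\rho_V(\ga)=D_{\mathcal T_\xi}(\overline\eta,\overline\ga)+2\rho_{N_\xi\oplus V}(\ga)\geq0 .
$$

This completes the induction. Theorem~\ref{Theo2} is the conjunction of (S) and of (N) for $V=0$. $\blacksquare$

\bigskip\noindent
\textbf{Proof of Theorem~\ref{Theo1}}

\medskip
For $x\in X$, consider the triple $\mathcal T=(G,G_x,1)$ and the normal space $N_x$ to the orbit of $x$. Since $\rho_{T_xX}=\rho_\g-\rho_{\g_x}+\rho_{N_x}$, the inequality in (ii) reads
$$
D_{\mathcal T}(\eta,\ga)+2\rho_{N_x}(\ga)\geq0 .
$$
If $L^2(X)$ is tempered, then so is $\ind_{G_x}^GL^2(N_x)$ for every $x$, by Lemma~\ref{Lem-Orbits}(i). Hence (i) implies (ii), by (N). Clearly (ii) implies (iii). Finally, assume (iii). By Lemma~\ref{Lem-Orbits}(iii) and (S), the representation $L^2(G/G_x)$ is tempered for almost every $x$. By Lemma~\ref{Lem-Orbits}(ii), $L^2(X)$ is tempered. $\blacksquare$

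\end{document}
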